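\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{introquestion}[introtheorem]{Question}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
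\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Singularities that a resolution can preserve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the classes of complex singularities which can always be kept by a partial resolution that creates no new singularities. They are the classes whose members are weighted cones with no derivations of negative degree and with reductive graded automorphism group. For finite classes, the same condition decides whether Koll\'ar's problem on minimal singularities has a finite answer in every dimension. In particular, an isolated hypersurface singularity can be preserved if and only if it is quasi-homogeneous. The main obstruction comes from the Hodge cohomology of the classifying stack of a group of automorphisms of the singularity.
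\end{abstract}

\maketitle

Let $X$ be a complex variety and $U\subset X$ a dense open subset. By a \emph{$U$-modification} of $X$ we mean a proper morphism $X'\to X$ from a possibly singular orbifold, which is an isomorphism over $U$ and in which $U$ is dense. If $U$ is smooth, Hironaka's theorem provides a smooth $X'$. Koll\'ar \cite[\S8, Problem 9]{Kol08} observed that the analogue for normal crossings fails if $X'$ has to be a variety, and asked which further singularities must be admitted. After work in low dimensions \cite{BM12,BLM12,BBR22}, the following was proved recently.

\begin{theorem*}[\cite{BB26,Wlo26}, see also \cite{AT26,BBB26}]
Let $X$ be of pure dimension and let $U$ be its normal crossings locus. Then $X$ has a $U$-modification with only normal crossings. If the modification is required to be a variety, finitely many singularities suffice in each dimension.
\end{theorem*}

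The problem makes sense for any kind of singularities on $U$. W\l odarczyk \cite[Introduction]{Wlo22} formulates it in this generality, asking that no new singularities appear and that the boundary have simple intersections, and he treats strict toroidal embeddings. Abramovich and Temkin \cite[\S3.1]{AT26} give a sufficient condition in terms of a resolution invariant and verify it for normal crossings.

We give a necessary and sufficient condition. Call a singularity \emph{polystable} if its complete local ring is isomorphic to $\widehat R[[s_1,\dots,s_m]]$, where $R=\bigoplus_{d\ge0}R_d$ is a finitely generated graded algebra with $R_0=\C$ such that
\begin{itemize}
\item $R$ has no nonzero derivation of negative degree, and
\item the group of graded automorphisms of $R$ is reductive.
\end{itemize}
The main result says that keeping any other singularity forces an unbounded family of new ones, already in a fixed dimension.

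\begin{introtheorem}\label{t:a}
Let $X_0$ be a variety with a singularity that is not polystable. There is an integer $l$ with the following property. For every variety $Z$ there exist a projective variety $X$ and a dense open subset $U\subset X$ such that
\begin{enumerate}
\item every singularity of $U$ occurs on $X_0\times\A^l$;
\item every $U$-modification of $X$ has a singularity that does not occur on $Z$.
\end{enumerate}
\end{introtheorem}

There is no other obstruction. Call a collection of effective Cartier divisors \emph{transversal} if every complete local ring can be written as $\cO[[s_1,\dots,s_m]]$ so that the divisors through the point are defined by distinct variables $s_i$.

\begin{introtheorem}\label{t:b}
Let $X$ be a variety and $U\subset X$ a dense open subset with only polystable singularities. There is a $U$-modification $X'\to X$, composed of blow-ups and root stacks, such that every singularity of $X'$ occurs on $U$ and $X'\setminus U$ is a union of transversal Cartier divisors. The orders of the stabilizers of $X'$ are bounded in terms of the set of singularities of $U$.
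\end{introtheorem}

A \emph{class} is a nonempty set $\cS$ of singularities such that $\cO\in\cS$ if and only if $\cO[[s]]\in\cS$, and such that the locus $X^{\cS}$ of points with singularity in $\cS$ is open in every variety $X$. We call it \emph{finite} if it has finitely many members of each dimension.

\begin{introcorollary}\label{c:main}
For a class $\cS$ the following are equivalent.
\begin{enumerate}
\item Every member of $\cS$ is polystable.
\item For every variety $X$ and every dense open $U\subset X^{\cS}$, there is a $U$-modification all of whose singularities occur on $U$.
\end{enumerate}
If $\cS$ is finite, they are also equivalent to each of the following.
\begin{enumerate}\setcounter{enumi}{2}
\item Every variety $X$ has an $X^{\cS}$-modification with singularities in $\cS$.
\item For every $n$ there is a finite list of singularities such that every variety $X$ of dimension at most $n$ has an $X^{\cS}$-modification which is a variety with singularities in the list.
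\end{enumerate}
\end{introcorollary}

For instance, the class generated by an isolated hypersurface singularity has these properties exactly when the singularity is quasi-homogeneous. For non-isolated singularities quasi-homogeneity is not enough; see Examples \ref{ex:hyp} and \ref{ex:conics}.

Both proofs study a torsor on the locus where the singularity is constant. Koll\'ar's argument for the pinch point uses the finite part of this torsor, whose ramification can be removed by root stacks. For Theorem \ref{t:a} we use its unipotent part to construct a characteristic class whose poles cannot be removed. For Theorem \ref{t:b} we extend its reductive part and then rescale the transversal directions. In the case of normal crossings, such a rescaling appears in the splitting theorem of \cite{BB26}.

We do not determine the smallest lists in Corollary \ref{c:main}(4). Our construction also involves choices, whereas the one for normal crossings can be made functorial.

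\begin{introquestion}
Can the modification in Theorem \ref{t:b} be chosen functorially for smooth morphisms?
\end{introquestion}

\subsection*{Conventions}
A variety is a reduced separated scheme of finite type over $\C$. An orbifold is a reduced separated Deligne--Mumford stack of finite type over $\C$ that contains a variety as a dense open substack. A singularity is the isomorphism class of a $\C$-algebra $\widehat\cO_{X,x}$, where $x$ is a closed point. It may be regular, and for an orbifold it is computed in an \'etale chart. Reductive groups may be disconnected. Characters are written additively.

\section{Automorphisms and frames along isosingular loci}\label{s:frames}

Two points with the same singularity have a common \'etale neighborhood \cite[Corollary 2.6]{Art69}; we refer to this as Artin's theorem. We also use the following result of Chiu and Hauser \cite[Theorems 1 and 2]{CH21}, due to Ephraim \cite{Eph78} in the analytic case. The \emph{isosingular locus} of $x\in X$, formed by the points with the same singularity as $x$, is locally closed and smooth. If $m$ is its dimension, then $\widehat\cO_{X,x}$ is isomorphic to
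\[
 \cO_m:=\cO[[s_1,\dots,s_m]],
\]
where $\cO=\widehat\cO_{Y,y}$ is a singularity with no smooth factor. Thus $X$ is \'etale locally isomorphic to $Y\times\A^m$, and the isosingular locus corresponds to $\{y\}\times\A^m$. These statements pass to orbifolds through \'etale charts.

Fix such an $\cO$, with maximal ideal $\fm$. By Zariski's lemma \cite[Theorem 30.1]{Mat89}, all derivations of $\cO$ preserve $\fm$. Hence the finite $\cO$-module $\fg=\Der\cO$ is the Lie algebra of the pro-algebraic group $G=\Aut\cO$. There is a Levi decomposition $G=L\ltimes G_u$, and every reductive subgroup is conjugate into $L$ \cite{HM69}. The kernel of $G\to\GL(\fm/\fm^2)$ is pro-unipotent. Its Lie algebra contains $\fm\fg$, which is closed by the Artin--Rees lemma. We put
\[
 K=\exp(\fm\fg),\qquad \bar G=G/K,\qquad \bar\fg=\fg/\fm\fg .
\]
Then $\bar G$ is a linear algebraic group with Levi subgroup $L$, and it acts on $\fm/\fm^2$. Let $\fu$ be the Lie algebra of its unipotent radical.

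Fix a maximal torus $T\subset L$ and let $\chi_1,\chi_2,\dots$ be its weights on $\fm/\fm^2$. The $\fm$-adic filtration of $\fg$ shows that
\begin{equation}\label{e:weights}
 \text{each weight of $\fm\fg$ is a weight of $\bar\fg$ plus a nonempty sum of the $\chi_j$.}
\end{equation}
A cocharacter $\lambda$ of $T$ that is positive on all $\chi_j$ gives $\cO=\widehat R$, where $R$ is the direct sum of its eigenspaces in $\cO$.

\begin{lemma}\label{l:criterion}
The singularity $\cO$ is polystable if and only if some cocharacter of $T$ is positive on all $\chi_j$ and on all weights of $\fu$. In this case $R$ can be chosen, as in the definition of polystability, so that $G$ preserves the ideals $R_{\ge d}\cO$.
\end{lemma}

\begin{proof}
Let $\cO=\widehat R$ be polystable. After conjugation, $L$ contains the graded automorphism group and the grading is given by a cocharacter of $T$. There are no derivations of negative degree, and those of degree zero are tangent to $L$. So the cocharacter is positive on $\fu$.

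Conversely, replace the given cocharacter by the sum $\lambda$ of its conjugates under $N_L(T)/T$. It has the same positivity and is central in $L$. By \eqref{e:weights} it is positive on the whole Lie algebra of $G_u$. Therefore the grading defined by $\lambda$ has no derivations of negative degree, its graded automorphism group is $L$, and both $L$ and $G_u$ preserve the ideals $R_{\ge d}\cO$.
\end{proof}

Let $\fM$ be the maximal ideal of $\cO_m$ and $\cD=\Der\cO_m=\fg[[s]]\oplus\bigoplus_i\cO_m\partial_{s_i}$. The ideal $I=\fm\cO_m$ is the largest proper $\cD$-stable ideal. It is therefore preserved by $\Aut\cO_m$, which acts on $I/\fM I=\fm/\fm^2$. The next lemma makes $\bar G$ a structure group for every $m$. Groups of outer symmetries play a similar role for singular foliations \cite{FL24}.

\begin{lemma}\label{l:pi}
There is a surjective homomorphism $\pi\colon\Aut\cO_m\to\bar G$ with connected kernel, compatible with the actions on $\fm/\fm^2$. It is trivial on automorphisms that fix $\cO$, and it sends an automorphism that fixes all $s_i$ to the class of its reduction modulo $(s)$.
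\end{lemma}

\begin{proof}
Let $\Psi$ be the group of automorphisms fixing $\cO$. Let $\Theta$ be the group of those that fix all $s_i$ and reduce to the identity modulo $(s)$. Both are connected. For any automorphism $\varphi$, the $\varphi(s_i)$ are coordinates on $\cO_m/I$. So $\varphi$ agrees on the $s_i$ with an element of $\Psi$, which shows $\Aut\cO_m=\Psi\Theta G$.

Let $K_m$ be the closed normal subgroup generated by $\Psi$, $\Theta$ and $K$. It is connected, and its Lie algebra lies in the closed invariant ideal $\fM\cD$. Hence it acts trivially on $I/\fM I$. Thus $G\cap K_m$ is pro-unipotent, with Lie algebra contained in $\fg\cap\fM\cD=\fm\fg$. It follows that $G\cap K_m=K$ and $(\Aut\cO_m)/K_m=\bar G$.
\end{proof}

Choose $r\ge1$ such that $\pi$ factors through the image $\Gamma$ of $\Aut\cO_m$ in $\GL(J)$, where $J=\cO_m/\fM^{r+1}$. For an orbifold $X$, let $\Sigma_X$ be the locus of points with singularity $\cO_m$, and let $\cP_X$ be the coherent sheaf of principal parts of order $r$. A \emph{frame} at $x\in\Sigma_X$ is an isomorphism from the fiber of $\cP_X$ at $x$ to $J$ that is induced by an isomorphism $\widehat\cO_{X,x}\to\cO_m$.

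An \'etale chart to $Y\times\A^m$, combined with the translations of $\A^m$, gives an algebraic family of frames. So the frames form a $\Gamma$-torsor over $\Sigma_X$, compatible with \'etale morphisms. Its degeneration at the boundary of $\Sigma_X$ is controlled by the singularities of $X$.

\begin{lemma}\label{l:frames}
For every variety $Z$ there is an integer $\mu\ge0$ with the following property. Let $X$ be an orbifold all of whose singularities occur on $Z$. Let $\cV\supset\C$ be a valuation ring with algebraically closed fraction field $\K$, and let $\gamma\colon\Spec\cV\to X$ send the generic point into a component $\Sigma_0$ of $\Sigma_X$. Let $t$ be a function near the image of $\gamma$ that vanishes on $\overline{\Sigma_0}\setminus\Sigma_0$, with $\gamma^*t\neq0$. Then there is a $\K$-valued frame $\tau$ over $\gamma$ with
\begin{equation}\label{e:bounded}
 t^{\mu}(J\otimes\cV)\subset\tau(\gamma^*\cP_X)\subset t^{-\mu}(J\otimes\cV).
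\end{equation}
\end{lemma}

\begin{proof}
Let $\widetilde\Sigma_X$ be the normalization of the closure of $\Sigma_X$, and let $\fa_X$ be the radical ideal of $\widetilde\Sigma_X\setminus\Sigma_X$. Then $\gamma$ lifts to $\widetilde\Sigma_X$, and $t\in\fa_X\cV$. We prove the claim for every nonzero $t\in\fa_X\cV$. All the objects involved are compatible with \'etale morphisms, and $\gamma$ lifts to every \'etale cover because $\cV$ is strictly henselian. By Artin's theorem we may therefore assume $X=Z$.

Choose an \'etale cover of $\Sigma_Z$ on which frames exist. Normalize each component of $\widetilde\Sigma_Z$ in a finite Galois extension containing the function fields of this cover. The preimage $\Sigma'$ of $\Sigma_Z$ then has a finite Zariski cover by sets $\Sigma'_i$ on which frames exist. Let $\mathcal I_i$ be the ideal of the closure of $\Sigma'\setminus\Sigma'_i$. Blow up $\fa_Z$ and $\sum\mathcal I_i$; this does not change $\Sigma'$. Where $\mathcal I_i$ generates the sum, all points of $\Sigma'$ belong to $\Sigma_i'$.

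We obtain a proper surjection $Z^*\to\widetilde\Sigma_Z$ and a finite affine cover $(Z_b^*)$ of $Z^*$ such that $\fa_Z$ is generated on $Z^*_b$ by one function $a_b$, and there is a frame $\tau_b$ over $\{a_b\ne0\}$. For large $\mu$, all $a_b^\mu\tau_b$ and $a_b^\mu\tau_b^{-1}$ extend to homomorphisms of coherent sheaves on $Z_b^*$. Finally, $\gamma$ lifts to some $Z_b^*$, and $t\in a_b\cV$.
\end{proof}

\section{Hodge cohomology and proof of Theorem \ref{t:a}}\label{s:a}

Let a linear algebraic group $B$ act on a smooth variety $W$. The Hodge cohomology $H^p([W/B],\Omega^q)$ is the cohomology of $\Omega^q$ on the simplicial scheme $B^\bullet\times W$. Suppose that $W$ is affine. Then a class is represented by a $q$-form on $B^p\times W$. Its pull-back along a morphism $S\to[W/B]$ is represented by the \v Cech cocycle obtained by substituting the transition functions of the torsor and the local maps to $W$.

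By \cite[Theorem 2.1]{Tot18}, which in characteristic zero goes back to Bott and to Simpson--Teleman, this group is canonically the $p$-th equivariant hypercohomology of the complex
\begin{equation}\label{e:cartan}
 \Omega^q_W\to\Omega_W^{q-1}\otimes\mathfrak b^*\to\dots\to\cO_W\otimes\Sym^q\mathfrak b^*
\end{equation}
in degrees $0,\dots,q$. The differential is contraction with the action of $\mathfrak b=\operatorname{Lie}B$.

If $T$ acts on a nilpotent Lie algebra $\fn$ and $\Lambda\subset X^*(T)\otimes\mathbb Q$ is a subspace, we write $\fn_\Lambda$ for the sum of the weight spaces with weights in $\Lambda$, and $\fn_\Lambda^{\rm ab}$ for its abelianization.

\begin{lemma}\label{l:class}
Let $H=T\ltimes N'\to B=T\ltimes N$ be a homomorphism that is the identity on $T$, where $N'$ and $N$ are unipotent with Lie algebras $\fn'$ and $\fn$. Let $\Lambda$ contain all weights of $\fn'$, and let $\chi\in\Lambda$ be a character. Assume:
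\begin{enumerate}
\item[(a)] whenever $-\chi$ is a nonempty sum of weights of $\fn'$, these weights span $\Lambda$;
\item[(b)] there is a polynomial function $f$ of weight $\chi$ on $\fn_\Lambda^{\rm ab}$, with $f(0)=0$, whose pull-back to $\fn'$ is nonzero.
\end{enumerate}
Let $W$ be the one-dimensional representation with character $\chi$ if $\chi\neq0$, and let $W=0$ otherwise. Then for some $p,q$ there is a class $\omega\in H^p([W/B],\Omega^q)$ that is nonzero on $[W/H]$ and vanishes on $[0/T]$.
\end{lemma}

\begin{proof}
Put $A=\Sym(\mathfrak t^*)/(\chi)$, and let $\fp\subset A$ be the prime ideal generated by $\Lambda$. The ring of functions on $\ker\chi\subset\mathfrak b$ is $A\otimes\Sym\fn^*$. Consider its Chevalley--Eilenberg complex for $\fn$,
\[
 A\otimes\Sym\fn^*\otimes\textstyle\bigwedge^\bullet\fn^*.
\]
Let $C(\fn)$ be the subcomplex spanned over $A$ by the nonconstant monomials of weight $\chi$. It is a complex of free $A$-modules.

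The group $H^i(C(\fn))$ is naturally a direct summand of $\bigoplus_qH^{q+i}([W/B],\Omega^q)$, and its elements vanish on $[0/T]$. For $\chi=0$ this follows from \eqref{e:cartan} and the equality $H^i(B,-)=H^i(\fn,-)^T$. For $\chi\ne0$, let $v$ be the coordinate on $W$ and take the part of \eqref{e:cartan} of degree one for the homotheties of $W$. It is the map $dv\otimes\Sym^{q-1}\mathfrak b^*\to v\otimes\Sym^q\mathfrak b^*$ given by multiplication by $\pm\chi$. This map is injective, and its cokernel consists of the functions of degree $q$ on $\ker\chi$, multiplied by $v$. So it suffices to show that $H^*(C(\fn))\to H^*(C(\fn'))$ is nonzero.

Choose a basis $\xi_k$ of $\fn$ of weight vectors, with weights $\alpha_k$, such that $[\xi_i,\xi_j]$ involves only $\xi_k$ with $k>i,j$. Let $u_k\in\Sym^1\fn^*$ and $\theta_k\in\bigwedge^1\fn^*$ be the dual generators, and give both the degree $3^k$. The differential sends $u_k$ to $\pm\alpha_k\theta_k$ plus terms of smaller degree, and it lowers the degree of $\theta_k$. Thus $C(\fn)$ has an increasing exhaustive filtration, starting from zero, whose graded pieces are direct sums of Koszul complexes. There is one for each nonzero tuple $(b_k)$ of nonnegative integers with $\sum b_k\alpha_k=-\chi$, namely the cochain Koszul complex on the elements $\pm b_k\alpha_k$ with $b_k>0$. The same description applies to $\fn_\Lambda$ and $\fn'$.

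After localization at $\fp$, such a Koszul complex is acyclic unless all its $\alpha_k$ lie in $\Lambda$. Hence $C(\fn)_\fp\to C(\fn_\Lambda)_\fp$ is a quasi-isomorphism. For $\fn'$, condition (a) says that each Koszul complex is formed from generators of $\fp$. So $H^i(C(\fn')_\fp)=0$ for $i<h$, where $h$ is the height of $\fp$.

Let $x_1,\dots,x_h$ be regular parameters of $A_\fp$. For a complex $C$ of free $A_\fp$-modules, the connecting maps for multiplication by the $x_j$ compose to a natural map
\[
 \beta\colon H^0(C/\fp C)\to H^h(C).
\]
If $H^i(C)=0$ for $i<h$, then inductively $H^i(C/(x_1,\dots,x_j)C)=0$ for $i<h-j$. In that case each connecting map, and hence $\beta$, is injective.

The function $f$ is a $0$-cocycle of $C(\fn_\Lambda)$ modulo $\fp$. Its image in $C(\fn')_\fp$ is nonzero modulo $\fp$ by (b). So $\beta(f)\in H^h(C(\fn_\Lambda))_\fp=H^h(C(\fn))_\fp$ has nonzero image in $H^h(C(\fn'))_\fp$. Clearing denominators finishes the proof.
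\end{proof}

We return to the notation of Section \ref{s:frames}. To build varieties from the class $\omega$, we need a group $H$ that acts algebraically on a model of $\cO$.

\begin{lemma}\label{l:subgroup}
Suppose that $\cO$ is not polystable, but that some cocharacter is positive on all $\chi_j$. Then there are a graded algebra $R$ with $\widehat R=\cO$, a subgroup $H=T\ltimes N'\subset G$ acting algebraically on $R$, and a Borel subgroup $B=T\ltimes N\subset\bar G$ containing the image of $H$, such that Lemma \ref{l:class} applies for some $\Lambda$ and some $\chi\in\sum_j\mathbb Z_{\ge0}\chi_j$.
\end{lemma}

\begin{proof}
Let $\cC$ be the rational cone generated by the $\chi_j$. No nontrivial nonnegative combination of the $\chi_j$ is zero. Call a finite set of characters \emph{negative} if the cone it generates meets $-\cC\setminus\{0\}$. By linear programming duality, a set is not negative if and only if some cocharacter is nonnegative on it and positive on all $\chi_j$.

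We first choose $B$, $\Lambda$, weights $\beta_i$ of $\fn_\Lambda^{\rm ab}$, a nonempty relation $\sum b_i\beta_i=-\chi$ with positive integers $b_i$, and a cocharacter $\lambda$ such that
\[
 \langle\chi_j,\lambda\rangle>0,\qquad\langle\beta_i,\lambda\rangle\le0\qquad\text{for all }i,j.
\]
We use that every weight of $\fn_\Lambda$ is a nonempty sum of weights of $\fn_\Lambda^{\rm ab}$.

\emph{Case A: the weights of $\bar\fg$ form a negative set.} Let $k$ be the least cardinality of a negative subset. By \eqref{e:weights}, a negative set of weights of $\fg$ also has at least $k$ elements. By Carath\'eodory's theorem, every negative set contains a linearly independent negative subset. Consequently
\begin{equation}\label{e:rank}
 \text{every negative set of weights of $\fg$ spans a space of dimension at least $k$.}
\end{equation}
Take a negative set of $k$ weights of $\bar\fg$ and let $\Lambda$ be its span. These weights are linearly independent, so we can choose $B\supset T$ such that all of them occur in $\fn$. Then $\fn_\Lambda^{\rm ab}$ has weights $\beta_1,\dots,\beta_k$ that form a negative set. After scaling, this gives the relation, with $\chi$ a nonzero sum of the $\chi_j$.

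If some combination $\sum a_i\beta_i$ with $a_i\ge0$ lay in $\cC\setminus\{0\}$, subtracting a suitable multiple of $(a_i)$ from $(b_i)$ would give a smaller negative set. So $\{-\beta_i\}$ is not negative, and $\lambda$ exists.

\emph{Case B: the weights of $\bar\fg$ do not form a negative set.} Take $\lambda$ nonnegative on them and positive on all $\chi_j$, and take any $B\supset T$. By Lemma \ref{l:criterion} and duality, some nontrivial nonnegative combination of the $\chi_j$ and the weights of $\fu$ is zero. Pairing with $\lambda$ shows that no $\chi_j$ occurs in it. Among all nonempty sums of weights of $\fn$ that equal zero, choose one whose terms span a space $\Lambda$ of least dimension. Then $\lambda$ vanishes on $\Lambda$. Rewriting the sum in terms of weights of $\fn_\Lambda^{\rm ab}$ gives the relation, with $\chi=0$.

In both cases let $R$ be defined by $\lambda$. Choose weight vectors $\xi_i\in\fg$ of weights $\beta_i$ whose images lie in $\fn_\Lambda$ and are nonzero in $\fn_\Lambda^{\rm ab}$. Let $\fn'$ be the Lie algebra they generate. It consists of derivations of $R$ of nonpositive degree, so it is finite-dimensional and preserves each $R_{\le d}$. It acts nilpotently there, because it is tangent to the pro-unipotent preimage of $N$ in $G$. Hence $H=T\ltimes\exp\fn'$ acts algebraically on $R$.

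For (b), take $f=\prod u_i^{b_i}$, where $u_i$ is a linear form of weight $-\beta_i$ on $\fn_\Lambda^{\rm ab}$ with $u_i(\xi_i)\ne0$. In Case A, condition (a) follows from \eqref{e:rank}. In Case B, $\lambda$ is positive on $\fm\fg$ by \eqref{e:weights}. So $\fn'$ embeds in $\fn_\Lambda$, and (a) follows from the minimality of $\Lambda$.
\end{proof}

Keep these data and a class $\omega$ from Lemma \ref{l:class}. We use the standard approximation of $[W/H]$ by a variety. Embed $H$ in some $\GL_k$, and let $M^\circ\subset M=\operatorname{Hom}(\C^k,\C^{k+c})$ be the set of injective maps, where $c>p+q$. Its complement has codimension $c+1$. Put
\begin{equation}\label{e:S}
 S=(W\times M^\circ)/H.
\end{equation}
This is a smooth irreducible quasi-projective variety with a morphism to $[W/H]$. Let $\bar S$ be a smooth projective compactification whose boundary $\partial$ is a simple normal crossings divisor.

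\begin{lemma}\label{l:notlog}
The pull-back $\omega_S\in H^p(S,\Omega^q)$ of $\omega$ is not in the image of $H^p(\bar S,\Omega^q(\log\partial))$.
\end{lemma}

\begin{proof}
The pull-back from $[W/H]$ to $[(W\times M)/H]$ is injective because of the zero section. The restriction from there to $S$ is injective in degree $p$, since the local cohomology of $\Omega^q$ along $H^\bullet\times W\times(M\setminus M^\circ)$ vanishes in degrees at most $c$. So $H^p([W/H],\Omega^q)$ injects into $H^p(S,\Omega^q)$.

As $M^\circ$ is $2c$-connected, $H^{p+q}(S,\C)$ is spanned by products of first Chern classes of the line bundles given by characters of $T$. These line bundles extend to $\bar S$. By \cite[3.2.13]{Del71},
\[
 H^p(\bar S,\Omega^q(\log\partial))=\gr_F^qH^{p+q}(S,\C).
\]
This space is therefore zero if $p\ne q$, and is spanned by products of Chern classes of the extended line bundles if $p=q$. So its image in $H^p(S,\Omega^q)$ consists of classes pulled back through $[W/H]\to[0/T]$.

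If $\omega_S$ were such a class, then by injectivity $\omega$ would agree on $[W/H]$ with the pull-back of a class $\omega'$ on $[0/T]$. Restricting to $[0/T]$ gives $\omega'=0$, whereas $\omega$ is nonzero on $[W/H]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:a}]
Remove the smooth factors from the given singularity to obtain $\cO$, which is not polystable. We distinguish two cases.
\begin{enumerate}
\item[(I)] No cocharacter is positive on all $\chi_j$. Then some nonempty sum of the $\chi_j$ is zero. Let $(Y,y)$ be an affine model of $\cO$, let $H=1$, let $B\supset T$ be any Borel subgroup of $\bar G$, and let $S=\A^m\subset\bar S=\PP^m$, with boundary $\partial$.
\item[(II)] Otherwise take the data of Lemma \ref{l:subgroup}, let $Y=\Spec R$ with vertex $y$, and define $S$ by \eqref{e:S}.
\end{enumerate}
In both cases arrange that $m=\dim S>\dim X_0$. By Artin's theorem there is an $l$ such that all singularities of $Y\times\A^m$ occur on $X_0\times\A^l$. For this we shrink $Y$ in case (I), and use the contracting $\mathbb G_m$-action in case (II).

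Fix $J$ and $\Gamma$ for this $m$, and put $\Gamma_B=\pi^{-1}(B)\subset\Gamma$. Given $Z$, let $\mu$ be as in Lemma \ref{l:frames}. In case (II), represent $\omega$ by a $q$-form on $B^p\times W$ and pull it back to $\Gamma_B^p\times W$. Write the result as a polynomial form, with coefficients of degree at most $d$, in the coordinate of $W$ and the entries of the matrices and their inverses. Put $\kappa=2\mu d+(2\mu+1)q$. In case (I) put $\kappa=0$.

\emph{Step 1: construction of $X$.} Choose a generically finite surjection $\bar S_1\to\bar S$ from a smooth irreducible projective variety, such that $\partial$ pulls back to $(\kappa+1)\Delta$ for an effective divisor $\Delta$. To obtain it, adjoin roots of local equations of $\partial$ and resolve. Put $S_1=\bar S_1\setminus\Delta$. Let $U\to S_1$ be the bundle with fiber $Y$ associated with the pull-back of the $H$-torsor on $S$. It satisfies (1). We identify $S_1$ with the section defined by $y$.

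Cover $\bar S_1$ by finitely many affine open sets $\bar S_a$ such that $\Delta$ has an equation $t_a$ on $\bar S_a$, and such that $S_a=\bar S_a\setminus\Delta$ has \'etale coordinates and a trivialization of the torsor. This is possible because line bundles extend to $\bar S_1$ and unipotent torsors on affine schemes are trivial. We get isomorphisms $U|_{S_a}=S_a\times Y$ and frames $\tau_a$ over $S_a$. By Lemma \ref{l:pi}, the maps $\pi(\tau_a\tau_{a'}^{-1})$ are the transition functions of the induced $B$-torsor. In case (II), the morphism to $[W/B]$ is given in these trivializations by maps $v_a\colon S_a\to W$. Choose $\nu>\mu$, in case (II) so large that each $t_a^{\nu-\mu}v_a$ is regular on $\bar S_a$.

Let $y_j$ be functions on $Y$ that vanish at $y$ and give a basis of $\fm/\fm^2$. Choose a projective compactification $X_1\to\bar S_1$ of $U$ whose boundary is the support of an effective Cartier divisor $D$. Let $\mathcal I$ be the ideal of the closure of $S_1$. For large $e$, every $t_a^{-\nu}y_j$ is a section of $\mathcal I(eD)$ over $\bar S_a$. Let $X$ be the blow-up of $X_1$ in $\mathcal I+\cO_{X_1}(-eD)$. It contains $U$, and the closure of $S_1$ lies in the chart where $\cO_{X_1}(-eD)$ generates this ideal. Hence
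\begin{equation}\label{e:small}
 t_a^{-\nu}y_j\text{ is regular on $X$ near the closure of $S_1$, over $\bar S_a$.}
\end{equation}
Suppose, contrary to (2), that all singularities of some $U$-modification $X'\to X$ occur on $Z$.

\emph{Step 2: frames along valuations.} The section $S_1$ has dimension $m$, so it is dense in a component $\Sigma_0$ of $\Sigma_{X'}$. It is closed in the preimage of $S_1$ under $X'\to\bar S_1$. Therefore $t_a$ vanishes on $\overline{\Sigma_0}\setminus\Sigma_0$ over $\bar S_a$.

By Chow's lemma for stacks and resolution, there is a generically finite surjection $S_2\to\overline{\Sigma_0}$ from a smooth irreducible projective variety. After blowing up, we may assume that the pull-back of $\cP_{X'}$ modulo torsion is a vector bundle $\mathcal E$. Let $\K$ be an algebraic closure of $\C(S_2)$.

Let $\cV\supset\C$ be a valuation ring of $\K$, with center over some $\bar S_a$. Lemma \ref{l:frames} gives a frame $\tau=g\tau_a$, with $g\in\Gamma(\K)$, that satisfies \eqref{e:bounded} for $t=t_a$. Since $\Gamma/\Gamma_B$ is projective and $\cV$ is strictly henselian, we have $\Gamma(\K)=\Gamma(\cV)\Gamma_B(\K)$. So we may assume $g\in\Gamma_B(\K)$.

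The frame $\tau$ sends the jet of $t_a^{-\nu}y_j$ to an element of $IJ\otimes\K$ whose class in $(\fm/\fm^2)\otimes\K$ is $t_a^{-\nu}\pi(g)y_j$. By \eqref{e:bounded} and \eqref{e:small}, the matrix of $\pi(g)$ on $\fm/\fm^2$ has entries in $t_a^{\nu-\mu}\cV$. The same then holds for its eigenvalues:
\begin{equation}\label{e:eigen}
 \chi_j(\pi(g))\in t_a^{\nu-\mu}\cV\quad\text{for all }j.
\end{equation}
In case (I), a nonempty product of these eigenvalues equals $1$. This is impossible when $\cV$ is centered on $\Delta$, which settles case (I). In case (II), either $W=0$ or $\chi$ is a nonempty sum of the $\chi_j$. So \eqref{e:eigen} gives $\pi(g)v_a\in W\otimes\cV$.

\emph{Step 3: a cocycle with bounded poles.} For each $\cV$, choose an affine neighborhood of its center in $S_2$ that lies over $\bar S_a$ and on which $\mathcal E$ is trivial. Let $\Phi_\cV\subset\cV$ be the finite set consisting of generators of its coordinate ring, the entries of $t_a^\mu\tau$ and $t_a^\mu\tau^{-1}$, and the coordinate of $\pi(g)v_a$. The Riemann--Zariski space of $\K/\C$ is quasi-compact. So there are finitely many such sets $\Phi_b$, with frames $\tau_b=g_b\tau_{a(b)}$, such that every valuation ring of $\K/\C$ contains one of them.

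Choose a generically finite surjection $S_3\to S_2$, with $S_3$ smooth, irreducible and projective, such that all elements of the $\Phi_b$ define morphisms $S_3\to\PP^1$. The open sets $O_b$ on which all elements of $\Phi_b$ are regular cover $S_3$. We write $\Delta$ also for its pull-back to $S_3$.

On $O_b\setminus\Delta$ the map $g_b$ is a morphism to $\GL(J)$, and hence to the closed subgroup $\Gamma_B$. Change the trivialization of the $B$-torsor there by $\pi(g_b)$. The new maps to $W$ are regular on $O_b$. The new transition functions are $\pi(\tau_b\tau_{b'}^{-1})$, and the matrices $\tau_b\tau_{b'}^{-1}$ and their inverses have poles bounded by $2\mu\Delta$. Their differentials have poles bounded by $(2\mu+1)\Delta$. By the definition of $\kappa$, the resulting \v Cech cocycle defines a class
\[
 \omega_3\in H^p(S_3,\Omega^q(\kappa\Delta))
\]
that extends the pull-back of $\omega_S$.

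\emph{Step 4: the trace.} Let $\rho\colon S_3\to\bar S$ be the composite, so that $\rho^*\partial=(\kappa+1)\Delta$. Logarithmic forms pull back to forms with at most simple poles along the support of $\Delta$. Thus pull-back gives a map
\[
 \rho^*\bigl(\Omega^{m-q}_{\bar S}(\log\partial)(-\partial)\bigr)\to\Omega^{m-q}_{S_3}(-\kappa\Delta).
\]
Dualizing it into $\Omega^m_{S_3}$ gives a map $\Omega^q_{S_3}(\kappa\Delta)\to\rho^*\Omega^q_{\bar S}(\log\partial)\otimes\cO_{S_3}(K_{S_3/\bar S})$. The trace $R\rho_*\cO_{S_3}(K_{S_3/\bar S})\to\cO_{\bar S}$ then yields
\[
 R\rho_*\Omega^q_{S_3}(\kappa\Delta)\to\Omega^q_{\bar S}(\log\partial).
\]
Over $S$, its composite with the pull-back of forms is multiplication by $\deg\rho$, as one checks where $\rho$ is finite \'etale. The image of $\omega_3/\deg\rho$ is therefore a class in $H^p(\bar S,\Omega^q(\log\partial))$ that restricts to $\omega_S$. This contradicts Lemma \ref{l:notlog}.
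\end{proof}

\section{The proof of Theorem \ref{t:b} and examples}\label{s:b}

We begin with reductive torsors. The last step of the following proof is the usual way of extending a rational map to a proper stack by extracting roots; compare \cite{Jeo25}.

\begin{lemma}\label{l:torsor}
For every reductive group $L$ there is an integer $n_L\geq1$ with the following property. Let $P$ be an $L$-torsor on a dense open substack $S$ of a smooth orbifold $\bar S$. There is a sequence of blow-ups $\bar S_1\to\bar S$ with centers outside $S$ such that the following holds. If $\bar S_2\to\bar S_1$ is a further such sequence, with $\bar S_2$ smooth and $\bar S_2\setminus S$ a simple normal crossings divisor, and if $n_L$ divides $n$, then $P$ extends to the stack of $n$-th roots of the components of this divisor.
\end{lemma}

\begin{proof}
Embed $L$ in $\GL_k$, and embed $\GL_k$ in a projective space $\PP$ by $g\mapsto[g:\det g^{-1}:1]$. The left action of $\GL_k$ and the right action of $L$ extend linearly to $\PP$. The points of $\GL_k$ have closed free $L$-orbits in an invariant affine chart, so they are stable.

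We apply Kirwan's partial desingularization \cite{Kir85}, \cite[Theorem 2.11]{ER21}. By canonical blow-ups and removal of unstable points, it replaces $\PP^{ss}$ by an $L$-variety $\widetilde\PP\supset\PP^s$ all of whose points are stable, with projective quotient. Since the construction is canonical, $\GL_k$ acts on $\widetilde\PP$ and on its linearization. So $\mathcal M=[\widetilde\PP/L]$ is a proper Deligne--Mumford stack with a $\GL_k$-action, and its coarse space has an equivariant projective embedding. The equivariant $L$-torsor $\widetilde\PP\to\mathcal M$ restricts to $\GL_k\to\GL_k/L$. Let $n_L$ be a common multiple of the orders of the stabilizers of $\mathcal M$.

Extend the rank $k$ vector bundle associated with $P$ to a coherent sheaf on $\bar S$. After blowing up a Fitting ideal, it becomes a vector bundle modulo torsion. Form the associated bundle with fiber $\mathcal M$. The reduction $P$ defines a section over $S$, along which the $L$-torsor pulls back to $P$. The bundle of coarse spaces embeds in a projective bundle, so its section extends after a further blow-up. This defines $\bar S_1$.

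It remains to lift the section. Over a strict henselization of $\bar S_2$, the preimage of the coarse section has the form $[Q/\Xi]$, where $Q$ is finite over the base and $\Xi$ is a stabilizer of $\mathcal M$. Away from the boundary, the lift is a $\Xi$-torsor with an equivariant map to $Q$. By Abhyankar's lemma, this torsor becomes trivial after taking $n$-th roots of the boundary components. The resulting map to $Q$ extends by finiteness and normality. Since $\mathcal M$ has finite diagonal, such extensions over a normal base are unique up to unique isomorphism. They therefore glue on the root stack.
\end{proof}

Let $V$ be an orbifold and let $S\subset V$ be a closed smooth substack. Assume that each component of $S$ is a component of the isosingular locus of a polystable singularity. For each of these singularities choose $R$ as in Lemma \ref{l:criterion}.

The ideals $R_{\ge d}\cO_m$ are stable under $G$ and under all derivations. By Lemma \ref{l:pi} they are stable under $\Aut\cO_m$. So the ideals generated by $R_{\ge d}$ in \'etale charts to $\Spec R\times\A^m$ agree on overlaps, as can be checked on completions. They define coherent ideals $F^d\subset\cO_V$, equal to $\cO_V$ outside $S$, and $F^1$ is the ideal of $S$. The charts show the following.
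\begin{enumerate}
\item[(F1)] There is a $w\ge1$ such that for $d\geq1$ the ideal $F^d$ is the sum of the products $F^{d_1}\cdots F^{d_k}$ with $1\le d_i\le w$ and $\sum d_i\ge d$.
\item[(F2)] The algebra $\gr_F\cO_V$ is \'etale locally isomorphic to $R\otimes\cO_S$. It is thus associated with a torsor under the reductive group of graded automorphisms of $R$.
\item[(F3)] Derivations of $\cO_V$ preserve $F$. The resulting map to the coherent sheaf of $\C$-derivations of degree zero of $\gr_F\cO_V$ is surjective.
\end{enumerate}

\begin{lemma}\label{l:rescale}
In this situation, let $V=X\setminus E$, where $X$ is an orbifold and $E$ is an effective Cartier divisor. Assume that the closure $\bar S\subset X$ is smooth and that the torsors of {\rm(F2)} extend to $\bar S$. Then there is a blow-up $X'\to X$ with center supported on $E$ such that the closure $S'\subset X'$ of $S$ is isomorphic to $\bar S$, and the singularity of $X'$ is locally constant along $S'$.

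Suppose moreover that we are given finitely many Cartier divisors on $X$ that are effective on $V$, contain no component of $S$, and restrict to effective divisors on $\bar S$. Then we can arrange that their pull-backs are effective near $S'$.
\end{lemma}

\begin{proof}
The extended torsors define a graded algebra $\cR$ on $\bar S$ that extends $\gr_F\cO_V$. The inclusion $j\colon V\to X$ is affine, so $j_*F^d\to j_*\gr_F^d\cO_V$ is surjective. For $1\le d\le w$, choose a coherent subsheaf $\cG_d\subset j_*F^d$ that restricts to $F^d$ on $V$ and has image exactly $\cR_d$.

For $\nu\geq0$, let $\mathcal A_\nu\subset j_*\cO_V$ be the $\cO_X$-algebra generated by the sheaves $\cG_d(\nu dE)$. For $e$ large relative to $\nu$, the stack $\Spec\mathcal A_\nu$ is an open chart of the blow-up $X'$ of the ideal
\[
 \cO_X(-eE)+\sum_{d=1}^w\cG_d((\nu d-e)E).
\]
The generators of $\mathcal A_\nu$ vanish on $S$. So the closure $S'$ of $S$ in this chart is isomorphic to $\bar S$. Being proper over $X$, it is closed in $X'$. We show that every large $\nu$ works.

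It suffices to treat finitely many affine \'etale charts $\Spec A$ of $X$. We may assume that on each of them $E$ has an equation $t$, the tangent bundle of $\bar S$ is trivial, and $\cR=R\otimes\cO_{\bar S}$. We identify sheaves with their modules of sections, so that $\mathcal A_\nu\subset A_t$ and $F^d\subset A_t$. By (F1),
\begin{equation}\label{e:absorb}
 \text{for $d\ge1$ and $f\in F^d$ there is a $c$ with $f\in t^{\nu d-c}\mathcal A_\nu$ for all $\nu$.}
\end{equation}
An element of $A_t$ whose restriction to $S$ is regular on $\bar S$ lies in $A+F^1$. By \eqref{e:absorb} it lies in $\mathcal A_\nu$ for large $\nu$. This proves the assertion about divisors.

Let $\vartheta$ be a member of a basis of vector fields on $\bar S$. By (F3), there are derivations $\delta$ and $\varepsilon$ of $A_t$ that induce $1\otimes\vartheta$ and the Euler derivation on $R\otimes\cO_S$, respectively. Choose $h\in A_t$ that restricts to $\vartheta(t)/t$ on $S$, and put
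\[
 \delta_\nu=\delta+\nu h\varepsilon.
\]
We claim that $\delta_\nu$ preserves $\mathcal A_\nu$ for large $\nu$. It suffices to check this on finitely many algebra generators $a$ of $A$, and on the elements $t^{-\nu d}g$ for finitely many module generators $g$ of $\cG_d$.

Both $\delta a$ and $h\varepsilon a$ restrict to regular functions on $\bar S$, so $\delta_\nu a\in\mathcal A_\nu$ for large $\nu$. Next,
\[
 \delta_\nu(t^{-\nu d}g)=t^{-\nu d}\Bigl(\delta g+\nu\Bigl(h\,\varepsilon g-d\cdot g\,\frac{\delta t}{t}\Bigr)-\nu^2d\cdot gh\,\frac{\varepsilon t}{t}\Bigr).
\]
We have $\delta g\in\cG_d+F^{d+1}$, because $1\otimes\vartheta$ preserves $\cR_d$. The coefficients of $\nu$ and $\nu^2$ lie in $F^{d+1}$ and do not depend on $\nu$. The claim now follows from \eqref{e:absorb} applied to $F^{d+1}$.

The vector field $\delta_\nu$ on $\Spec\mathcal A_\nu$ is tangent to $S'$ and restricts to $\vartheta$. The holomorphic flows of these fields are local automorphisms of the analytic space, and they move each point of $S'$ to all nearby points of $S'$. Hence the singularity is locally constant along $S'$.
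\end{proof}

\begin{proof}[Proof of Theorem \ref{t:b}]
Let $c(x)$ be the dimension of the singularity at $x$ after its smooth factors are removed. On $\Spec R\times\A^m$, the function $c$ equals $\dim R$ on $\{0\}\times\A^m$. It is smaller elsewhere, because the Euler field does not vanish there. So on an orbifold with polystable singularities, $c$ is upper semicontinuous, its level sets are smooth, and the singularity is locally constant on each of them.

Divisors are transversal at $x$ if and only if their equations restrict to part of a coordinate system on the isosingular locus. Equivalently, their differentials are independent on the values at $x$ of local vector fields. This is an open condition.

Only finitely many singularities occur on $U$. Let $n$ be a common multiple of the integers $n_L$ attached to their graded automorphism groups. By descending induction on $c$, we modify $X$ and construct an open substack $V\supset U$ such that:
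\begin{enumerate}
\item[(i)] every singularity of $V$ occurs on $U$, and $V\setminus U$ is a union of transversal Cartier divisors $D_j$ on $V$;
\item[(ii)] the set $V_{>c}=\{x\in V\mid c(x)>c\}$ is closed in $X$.
\end{enumerate}
For $c=\dim X$ take $V=U$. When $c=-1$ is reached, $V$ is closed and dense, so $V=X$.

We pass from $c$ to $c-1$. After blow-ups that are isomorphisms over $V$, each $D_j$ extends to an effective Cartier divisor on $X$, and $X\setminus V$ is the support of an effective Cartier divisor $E$. We keep these names for their pull-backs. All further centers lie in the closed set $X\setminus V$, which is disjoint from $V_{>c}$. So we may work on $X\setminus V_{>c}$ and glue. There $S=\{x\in V\mid c(x)=c\}$ is closed in $V$. Let $\bar S$ be its closure.

A blow-up of $\bar S$ with center outside $S$ is induced, as a strict transform, by the blow-up of $X$ in the same center. In this way we make $\bar S$ smooth and perform the blow-ups of Lemma \ref{l:torsor}. We then make $\bar S\setminus S$ a divisor whose components $C_i$, together with the closures of the $D_j\cap S$, have simple normal crossings. For this we use log resolution preserving the simple normal crossings locus \cite[Proposition 6 and \S7]{Kol08}. It commutes with smooth morphisms and therefore applies to orbifolds.

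Next blow up the $C_i$ in $X$. This leaves $\bar S$ unchanged and gives Cartier divisors, disjoint from $V$, that cut out the $C_i$ on $\bar S$. Pass to the stack of their $n$-th roots $E_i$. The new $\bar S$ is the corresponding root stack of the old one, so the torsors of (F2) extend to it. Write $C_i=E_i|_{\bar S}$ again, and
\[
 E|_{\bar S}=\sum_i a_iC_i,\qquad D_j|_{\bar S}=\overline{D_j\cap S}+\sum_ia_{ji}C_i,
\]
where $a_i>0$. Apply Lemma \ref{l:rescale} with the divisors $E-\sum a_iE_i$ and $D_j'=D_j-\sum_ia_{ji}E_i$.

The first divisor becomes effective near $S'$ and restricts to zero on $S'$. So $E=\sum a_iE_i$ near $S'$. The divisors $D_j'$ and $E_i$ are effective near $S'$, and their union there is the complement of $U$. They are transversal at the points of $S'$, because $S'$ is locally the isosingular locus.

Now enlarge $V$ by a small neighborhood of $S'$. By Artin's theorem and the openness of transversality, (i) holds for the divisors $D_j'$ and $E_i$, and the only new points with $c(x)\ge c$ are those of $S'$. The new set $V_{>c-1}$ is $V_{>c}\cup S'$, which is closed. This completes the induction.

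Blow-ups are representable, and we took $n$-th roots in at most $\dim X+1$ rounds. So every stabilizer has exponent dividing $n^{\dim X+1}$. Since $U$ is dense, a stabilizer acts faithfully on the complete local ring, and hence on its cotangent space. By Burnside's theorem, the order of a finite linear group is bounded in terms of its exponent and its degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
A class contains the regular local rings, so $X^\cS$ is dense in $X$. By Theorem \ref{t:b}, (1) implies (2) and (3).

For (4), take the coarse space of the orbifold in Theorem \ref{t:b}. It is a variety, since root stacks do not change coarse spaces and blow-ups induce projective morphisms between them. Its complete local rings are rings of invariants of finitely many members of $\cS$ under finite groups of bounded order. Each such group is conjugate into a Levi subgroup of the automorphism group. A linear algebraic group has only finitely many conjugacy classes of subgroups of a given finite order, so the list is finite.

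If (1) fails, choose a variety $X_0=X_0^\cS$ with a singularity that is not polystable, and apply Theorem \ref{t:a}. Taking $Z=X_0\times\A^l$ disproves (2). The varieties $X$ of that theorem have dimension at most $\dim X_0+l$, and their $X^\cS$-modifications are $U$-modifications. Any finite set of singularities occurs on a single variety $Z$. So (3) and (4) also fail when $\cS$ is finite.
\end{proof}

\begin{example}\label{ex:hyp}
An isolated hypersurface singularity is polystable if and only if it is quasi-homogeneous. Only one direction needs an argument. By \cite{Sai71}, a quasi-homogeneous one has an equation $f=g(x)+z_1^2+\dots+z_k^2$ of weighted degree $1$, where the $z_i$ have weight $1/2$ and the $x_i$ have rational weights in $(0,1/2)$.

The partial derivatives $f_i$ form a regular sequence. So the derivations of $\C[x,z]/(f)$ are generated by the Euler field and the fields $f_i\partial_j-f_j\partial_i$. The latter have degree $1-w_i-w_j\ge0$, where the $w_i$ are the weights. The part of degree zero is the Lie algebra of the reductive group $\mathbb G_m\cdot\mathrm{SO}_k$.

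Thus all singularities of transversal type ADE can be preserved. On the other hand, no finite list of minimal singularities exists for the transversal type $x^5+y^5+x^3y^3$.
\end{example}

\begin{example}
The following singularities are polystable, so Theorem \ref{t:b} applies to them. We remove smooth factors first.
\begin{enumerate}
\item Unions of hyperplanes and generic determinantal varieties, with the standard grading. A derivation of negative degree would be constant and would give a smooth factor. The identity component of the linear symmetry group is a torus in the first case and acts irreducibly in the second.
\item Quotients $\C^k/\Xi$ by finite groups, which we may assume to contain no pseudo-reflections. Derivations lift to invariant vector fields. Those of degree zero form the Lie algebra of the reductive group $\GL_k^\Xi$.
\item Normal toric singularities, graded by the sum of the primitive generators $\rho_i$ of the rays. A homogeneous derivation of nonpositive degree is either tangent to the torus or belongs to a Demazure root $e$. Here one $\langle e,\rho_i\rangle$ equals $-1$, the others are nonnegative, and the root space is a line. A root of negative degree gives a smooth factor. If $e$ has degree zero, then $-e$ is also a root, and the two derivations generate $\mathfrak{sl}_2$. So the graded automorphism group has trivial unipotent radical.
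\end{enumerate}
\end{example}

\begin{example}\label{ex:conics}
Consider the cone $(xz-y^2)(xz-y^2+z^2)=0$ over two conics that meet in a single point. The identity component of its linear symmetry group is $\mathbb G_m\times\mathbb G_a$, where $\mathbb G_a$ is generated by $\xi=2y\partial_x+z\partial_y$. The linear part of any formal automorphism preserves the cone. So $T$ is the group of homotheties, and $\xi$ gives an element of $\fu$ of weight zero. By Lemma \ref{l:criterion} the vertex is not polystable. The other singular points have transversal type $A_7$. This gives a finite class of quasi-homogeneous singularities that cannot be preserved.

The cone $z(xz-y^2)=0$ is also invariant under $\xi$. By Saito's criterion, its derivations are generated by $\xi$ and two diagonal vector fields. For the weights $(1,2,3)$ the field $\xi$ has degree one, so this singularity is polystable, although its linear symmetry group is not reductive.
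\end{example}

\end{document}
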